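\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sub-lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\An{{\mathcal A}}
\newcommand\Co{{\mathcal C}}
\newcommand\D{{\mathcal D}}
\newcommand\Hs{{\mathcal H}}
\newcommand\Lp{{\mathcal L}}
\newcommand\Or{{\mathcal O}}
\newcommand\X{{\mathcal X}}
\newcommand\R{{\mathbb R}}
\newcommand\To{{\mathbb T}}
\newcommand\Z{{\mathbb Z}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\de{d^\flat}
\newcommand\Id{\operatorname{Id}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Fix{\operatorname{Fix}}
\newcommand\dv{\operatorname{div}}
\newcommand\dist{\operatorname{dist}}
\newcommand\per{\operatorname{per}}
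\newcommand\rad{\operatorname{rad}}

\begin{document}

\title[Beyond Kitaev's disc]{Fredholm determinants of Anosov maps: beyond Kitaev's disc, and its optimality on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dynamical determinant of a $\Co^{r+1}$ Anosov diffeomorphism is known to be holomorphic, with zeroes given by the spectrum of the transfer operator, in a disc found by Kitaev and by Baladi and Tsujii. I obtain the same conclusion in a new disc which, on open sets of maps in every dimension $d\ge3$, is larger by an arbitrary factor. In dimension two no improvement is possible: for a generic map, the boundary of the old disc is a natural boundary of the determinant.
\end{abstract}
\maketitle

\section{Introduction}

Dynamical determinants compute the Ruelle resonances of a hyperbolic system from its periodic orbits (see \cite{Babook} for a general account). For analytic systems they are entire functions \cite{Ru,Rug}. In finite smoothness the basic question is how far they can be continued. Here I study this question for the determinant $\de_T$, see \eqref{eq:det}, associated with the SRB measure of a $\Co^{r+1}$ Anosov diffeomorphism $T$.

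Let $\lambda>1$ be the hyperbolicity constant. Kitaev \cite{Ki} continued $\de_T$ to a disc of radius $R_r(T)\ge\lambda^{r/2}$, without a spectral interpretation. Liverani \cite{Li} identified the zeroes with inverse eigenvalues of the transfer operator in a smaller disc, of radius about $\lambda^{r/8}$ for large $r$, which was enlarged in \cite{LT}. Baladi and Tsujii \cite{BT} then obtained the spectral interpretation in the whole of Kitaev's disc, and gave a variational formula for $R_r(T)$. To my knowledge this is the best result to date. They also expressed the belief that the underlying bound on the essential spectral radius is optimal. J\'ez\'equel \cite{Je} discussed sharpness through explicit examples, among them determinants that are not entire and determinants of infinite order. As he points out, his examples are not Anosov and their weights are not the natural ones.

This paper shows that whether $R_r(T)$ is optimal depends on the dimension. The radius $R_r(T)$ is governed by the weakest Lyapunov exponents. When $d\ge3$ the weak direction may twist along the unstable leaves, and then a density that is smooth along these leaves cannot stay aligned with it. This gives a new disc (Theorem \ref{thm:main}). On suitable open sets the new radius is as large as one wishes, while $R_r(T)$ is as close to $1$ as one wishes (Theorem \ref{thm:open}). When $d=2$ there is no room for twisting, and the disc of radius $R_r(T)$ is generically the exact domain of existence of $\de_T$ (Theorem \ref{thm:sharp}).

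Several ideas are borrowed. The passage from spectrum to periodic orbits is a variant of the mollified trace of \cite{Li}. Norms containing a derivative along an invariant foliation appear in \cite{BKL,Ba}. The gain from transversal directions is due to Tsujii and his coauthors in the non-invertible setting \cite{AGT,Ts}; see also \cite{Fa}. Averaged symbols on negative Sobolev spaces are used for random maps in \cite{DD}, and non-integrability yields a robust spectral gap near time-one maps of Anosov flows in \cite{TZ}.

The paper is arranged as follows. Section \ref{sec:results} states the theorems and derives Theorems \ref{thm:main} and \ref{thm:sharp} from three estimates, which are proven in sections \ref{sec:ess}, \ref{sec:trace} and \ref{sec:pert}. Theorem \ref{thm:open} is proven in section \ref{sec:open}. Two regularity statements are left to the appendix.

\begin{rem}
Unless otherwise stated, $C$ denotes a constant that may depend on the map and on the fixed parameters, and may change from line to line.
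\end{rem}

\section{The results}\label{sec:results}

As in \cite{Li}, the manifold is $\To^d=\R^d/\Z^d$. For real $r>0$, let $\An^{r+1}_d$ be the set of $\Co^{r+1}$ Anosov diffeomorphisms of $\To^d$, with the $\Co^{r+1}$ topology. For a diffeomorphism $F$ put $(F_*h,\vf):=(h,\vf\circ F)$. The transfer operator of $T$ is $\Lp:=T_*$, and
\begin{equation}\label{eq:det}
\de_T(z):=\exp\Big(-\sum_{n\ge1}\frac{z^n}{n}\Gamma_n(T)\Big),\qquad
\Gamma_n(T):=\sum_{x\in\Fix T^n}\frac1{|\det(\Id-D_xT^n)|}.
\end{equation}
For an ergodic measure $\mu$, let $-\chi^s_\mu<0<\chi^u_\mu$ be the negative and the positive Lyapunov exponent closest to zero. Set
\begin{equation}\label{eq:BT}
\frac1{R_r(T)}:=\inf_{\substack{p,q>0\\p+q<r}}\exp\sup_\mu\Big\{h_\mu-\int\log|\det DT|_{E^u}|\,d\mu-\min(p\chi^s_\mu,q\chi^u_\mu)\Big\}.
\end{equation}
By \cite[Theorem 1.5]{BT}, $\de_T$ is holomorphic in $|z|<R_r(T)$, and its zeroes there are the inverses of the eigenvalues of $\vf\mapsto\vf\circ T$ on suitable spaces.

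\begin{defin}
Let $r\ge2$. A map $T\in\An^{r+1}_d$ is {\em bunched} if $E^u$ is an orientable line field and, for some $m\ge1$,
\[
\sup_x\|D_xT^{-m}\|\,\|D_xT^{-m}|_{E^u}\|<1 .
\]
\end{defin}
This is an open condition. The inequality is automatic if $d\geq 3$, $\dim E^u=1$ and $T$ preserves volume.

Given a bunched map, fix a smooth one-form $\ell$ that does not vanish on $E^u$. Let $V$ be the vector field spanning $E^u$ with $\ell(V)=1$. Define $\kappa$ by $V\circ T=\kappa\,DT\,V$, and put $\kappa^{(m)}:=\prod_{j<m}\kappa\circ T^j$.

\begin{lem}\label{lem:reg}
The field $V$ is $\Co^1$, and there is a unique $\omega\in\Co^1$ such that
\begin{equation}\label{eq:omega}
\omega\circ T=\kappa\,\omega+V\kappa .
\end{equation}
The pair $(V,\omega)\in\Co^1\times\Co^0$ depends continuously on $T$.
\end{lem}

Fix $s\in(0,1)$ and a Euclidean norm $|\cdot|$ on $\R^d$. Let $\Delta$ be the corresponding Laplacian, and let $\|h\|:=\|(1-\Delta)^{-s/2}h\|_{L^2}$ be the norm of $H^{-s}$. Define $\Hs^s$ as the completion of $\Co^\infty$ for the Hilbert norm
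\[
\big(\|h\|^2+\|\D h\|^2\big)^{1/2},\qquad \D h:=\dv(hV)-\omega h .
\]
Since $\D:H^{-s}\to H^{-s-1}$ is continuous, $\Co^1\subset\Hs^s\subset H^{-s}$. A change of Euclidean norm gives an equivalent norm on $\Hs^s$.

Let $\phi_t$ be the flow of $V$ and $w_t:=\exp\int_0^t\omega\circ\phi_\tau\,d\tau$. For a $\Co^1$ diffeomorphism $F$ and a covector $\xi\ne0$, put
\[
a_F(x,\xi):=|\det D_xF|^{-1}\,|\xi\circ(D_xF)^{-1}|^{-2s}.
\]
Finally, set
\begin{equation}\label{eq:theta}
\begin{split}
\theta_m&:=\sup_{\substack{x,\ |\xi|=1\\ \xi(V(x))=0}}
\frac{\int_0^1w_t(x)^2\,a_{T^m\circ\phi_t}(x,\xi)\,dt}{\int_0^1w_t(x)^2\,a_{\phi_t}(x,\xi)\,dt},\\
\vartheta_m&:=\sup_{x,\ |\xi|=1}\kappa^{(m)}(x)^2\,a_{T^m}(x,\xi),
\end{split}
\end{equation}
and $\rho_s(T):=\inf\max\{\theta_m,\vartheta_m\}^{1/(2m)}$, the infimum being over $m\ge1$ and over the Euclidean norms. The essential feature is that $\theta_m$ averages along an unstable leaf {\em before} taking the worst covector.

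\begin{thmm}\label{thm:main}
Let $r\ge2$, let $T\in\An_d^{r+1}$ be bunched, and suppose that $\rho_s(T)<1$. Then $\de_T$ extends holomorphically to the disc
\[
|z|<\rho_s(T)^{-\frac r{r+d}} .
\]
In this disc $\de_T(z)=0$ if and only if $1/z$ is an eigenvalue of $\Lp$ on $\Hs^s$, and the order of the zero is the algebraic multiplicity of the eigenvalue.
\end{thmm}

\begin{thmm}\label{thm:open}
For every $d\ge3$, $r\ge2$ and $\eta>0$ there is a non-empty open set of bunched maps $T\in\An_d^{r+1}$ for which
\[
R_r(T)<1+\eta\qquad\text{and}\qquad\rho_{1/8}(T)^{-\frac r{r+d}}>\eta^{-1}.
\]
\end{thmm}

\begin{thmm}\label{thm:sharp}
Let $r>0$. For $T$ in a residual subset of $\An_2^{r+1}$, the function $\de_T$ has no meromorphic continuation across any point of the circle $|z|=R_r(T)$. For a residual set of $\Co^\infty$ Anosov diffeomorphisms of $\To^2$, the entire function $\de_T$ has infinite order. Both statements also hold within the area preserving maps.
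\end{thmm}

\begin{rem}
Some hypothesis is needed to go beyond $R_r$ in every dimension $d\ge4$ as well. Let $T$ be as in the first statement of Theorem \ref{thm:sharp}, and let $A$ be a hyperbolic automorphism of $\To^{d-2}$ whose exponents are stronger than all those of $T$. Then $\Gamma_n(A)=1$, so $\de_{T\times A}=\de_T$. Moreover $R_r(T\times A)\ge R_r(T)$ by \eqref{eq:BT}. Hence the two radii are equal, and the circle is again a natural boundary.
\end{rem}

\begin{rem}
I do not determine the exact generic radius for $d\ge3$, and I do not claim that the exponent $r/(r+d)$ is sharp. Theorem \ref{thm:open} shows only that the generic radius is not given by \eqref{eq:BT}, and can exceed it by any factor.
\end{rem}

Theorem \ref{thm:main} follows from the next two estimates.

\begin{prop}\label{prop:ess}
If $T$ is bunched, then $\Lp$ is bounded on $\Hs^s$, with essential spectral radius at most $\rho_s(T)$.
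\end{prop}

\begin{lem}\label{lem:trace}
Let $T$ be bunched, $\rho_s(T)<\sigma<1$ and $\bar\sigma:=\sigma^{r/(r+d)}$. Suppose that no eigenvalue of $\Lp$ on $\Hs^s$ has modulus $\sigma$ or $\bar\sigma$. Then, summing over the eigenvalues $\zeta$ with multiplicity,
\[
\Gamma_n(T)=\sum_{|\zeta|>\bar\sigma}\zeta^n+\Or(\bar\sigma^n).
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:ess}, Lemma \ref{lem:trace} applies to all but countably many $\sigma\in(\rho_s(T),1)$. It shows that $\de_T(z)/\prod_{|\zeta|>\bar\sigma}(1-z\zeta)$ is the exponential of a power series converging in $|z|<1/\bar\sigma$. Now let $\sigma$ decrease to $\rho_s(T)$.
\end{proof}

For Theorem \ref{thm:sharp} one needs to move a single trace, by the largest possible amount, without moving the preceding ones.

\begin{lem}\label{lem:pert}
Let $r>0$, $T\in\An_2^{r+1}$ and $R>R_r(T)$. For an unbounded set of integers $m$ there are area preserving $\Co^\infty$ diffeomorphisms $S_m$, with $\|S_m-\operatorname{id}\|_{\Co^{r+1}}\to0$, such that $T_m:=S_m\circ T$ satisfies
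\[
\Gamma_j(T_m)=\Gamma_j(T)\ \text{ for all } j<m,\qquad|\Gamma_m(T_m)-\Gamma_m(T)|\ge R^{-m}.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Consider the countable family of domains $\Omega$ which are the union of a disc centred at $0$ and a second disc meeting it, with rational centres and radii. They are simply connected. Let $\Psi$ map the unit disc conformally onto $\Omega$ with $\Psi(0)=0$, and put $\rad\Omega:=|\Psi'(0)|$.

For an integer $M$, let $F_{\Omega,M}$ be the set of $T\in\An_2^{r+1}$ such that $\de_T$ extends holomorphically to $\Omega$ with $|\de_T|\le M$. Each $\Gamma_n$ is continuous in $T$, so $F_{\Omega,M}$ is closed by Montel's theorem. I claim that
\begin{equation}\label{eq:int}
T\in\operatorname{int}F_{\Omega,M}\quad\Longrightarrow\quad\rad\Omega\le R_r(T).
\end{equation}
Take $R>R_r(T)$ and the maps $T_m$ of Lemma \ref{lem:pert}. They converge to $T$, so they lie in $F_{\Omega,M}$ for large $m$. Then $f:=\de_{T_m}-\de_T$ is bounded by $2M$ on $\Omega$, and
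\[
f(z)=-\frac{\Gamma_m(T_m)-\Gamma_m(T)}m\,z^m+\Or(z^{m+1}).
\]
Cauchy's estimate for $f\circ\Psi$ gives $(\rad\Omega/R)^m\le2Mm$. Hence $\rad\Omega\le R$, which proves \eqref{eq:int}.

The boundaries of the closed sets $F_{\Omega,M}$ are nowhere dense. Let $T$ lie outside all of them, a residual condition. If $\de_T$ continues meromorphically across a point of the circle, it continues holomorphically across a nearby point. So it is holomorphic on the union of $\{|z|<R_r(T)\}$ and a small disc centred on the circle. By the Schwarz lemma this union has conformal radius larger than $R_r(T)$. By Carath\'eodory's kernel theorem, so has some relatively compact subdomain $\Omega$ in our family. Then $T$ belongs to some $F_{\Omega,M}$, hence to its interior, contradicting \eqref{eq:int}.

In the $\Co^\infty$ case, the maps whose determinant has finite order form the union of the closed sets $F_k:=\{T:|\de_T(z)|\le k\exp|z|^k\text{ for all }z\}$. If $T$ were interior to $F_k$, then for some $r$ the set $F_k$ would contain all smooth maps that are $\Co^{r+1}$-close to $T$. The maps $T_m$ are smooth, so the argument for \eqref{eq:int} with $\Omega=\{|z|<2R_r(T)\}$ gives a contradiction.

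Finally, $T_m$ preserves area if $T$ does, so the same proofs work among area preserving maps.
\end{proof}

\section{Proof of Proposition \ref{prop:ess}}\label{sec:ess}

Interpolation between $L^2$ and $H^1$, followed by duality, gives two facts. Multiplication by $w\in\Co^1$ has norm at most $C\|w\|_{\Co^1}$ on $H^{-s}$. For a $\Co^1$ diffeomorphism $F$ the operator $F_*$ is bounded on $H^{-s}$, and its norm is at most $1+o(1)$ as $F\to\operatorname{id}$ in $\Co^1$.

For a test function $\vf$, the definition of $\kappa$ and \eqref{eq:omega} give
\[
\big((V+\omega)\vf\big)\circ T=(V+\omega)(\kappa\cdot\vf\circ T).
\]
The transpose of $V+\omega$ is $-\D$. Hence $\D\Lp=\Lp\kappa\D$, so $\Lp$ is bounded on $\Hs^s$ and
\begin{equation}\label{eq:comm}
\D\Lp^mh=\Lp^m(\kappa^{(m)}\D h).
\end{equation}
Next put $P_th:=(\phi_t)_*(w_th)$. The function $\psi_t:=w_t\cdot\vf\circ\phi_t$ solves $\partial_t\psi_t=(V+\omega)\psi_t$. Therefore $P_th-h=-\int_0^tP_\tau\D h\,d\tau$ in the weak sense, and
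\begin{equation}\label{eq:flow}
\|P_th-h\|\le C\|\D h\|\qquad(h\in\Hs^s,\ 0\le t\le1).
\end{equation}

\begin{lem}\label{lem:defect}
Let $h_j\to0$ weakly in $H^{-s}$. Along a subsequence, there is a finite positive measure $\nu$ on $\To^d\times\{|\xi|=1\}$ such that
\begin{equation}\label{eq:defect}
\lim_j\|F_*(wh_j)\|^2=\int w^2a_F\,d\nu
\end{equation}
for every $\Co^1$ diffeomorphism $F$ and every real $w\in\Co^1$. If $\|\D h_j\|\to0$, then $\nu$ is supported in $\{\xi(V(x))=0\}$.
\end{lem}

\begin{proof}
Let $J:=(1-\Delta)^{1/2}$ and $f_j:=J^{-s}h_j$, so that $f_j\to0$ weakly in $L^2$. By \cite{Ge}, along a subsequence there is a measure $\nu$ such that $\langle Bf_j,f_j\rangle_{L^2}\to\int b\,d\nu$ for every classical pseudodifferential operator $B$ of order $0$, where $b$ is the principal symbol of $B$.

If $F$ and $w$ are smooth, then $\|F_*(wh_j)\|^2=\langle Bf_j,f_j\rangle$ with $B=J^swF^*J^{-2s}F_*wJ^s$, where $F^*\vf=\vf\circ F$. By the change of variables formula for pseudodifferential operators, $b=w^2a_F$ on $|\xi|=1$. This is \eqref{eq:defect}.

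In general, approximate $F$ and $w$ in $\Co^1$ by smooth $F'$ and $w'$. Then $F_*=G_*F'_*$ with $G$ close to the identity in $\Co^1$, so $G_*$ and its inverse have norm at most $1+o(1)$. Also $\|(w-w')h_j\|=o(1)$ uniformly in $j$. So both sides of \eqref{eq:defect} pass to the limit.

Suppose now that $\|\D h_j\|\to0$. By compactness $\omega h_j\to0$ in $H^{-s-1}$, and so $\dv(h_jV)\to0$ in $H^{-s-1}$. For a smooth vector field $Y$ it follows that
\[
\int\xi(Y)^2\,d\nu=\lim_j\|\dv(h_jY)\|^2_{H^{-s-1}}\le C\|Y-V\|_{\Co^1}^2 .
\]
Letting $Y\to V$ proves the last claim.
\end{proof}

Fix $m$ and the Euclidean norm. Let $\zeta$ be a point of maximal modulus in the spectrum of the image of $\Lp$ in the Calkin algebra of $\Hs^s$. Being a boundary point of that spectrum, it has a singular sequence: there are unit vectors $h_j\in\Hs^s$, converging weakly to $0$, with $(\Lp-\zeta)h_j\to0$. Then also $(\Lp^m-\zeta^m)h_j\to0$. It suffices to show that $|\zeta|^{2m}>\vartheta_m$ implies $|\zeta|^{2m}\le\theta_m$.

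Apply Lemma \ref{lem:defect} to $g_j:=\D h_j$, obtaining a measure $\nu'$ of mass $\lim\|g_j\|^2$. By \eqref{eq:comm},
\[
|\zeta|^{2m}\lim\|g_j\|^2=\lim\|\Lp^m(\kappa^{(m)}g_j)\|^2=\int(\kappa^{(m)})^2a_{T^m}\,d\nu'\le\vartheta_m\lim\|g_j\|^2 .
\]
Thus $\|\D h_j\|\to0$ and $\|h_j\|\to1$. Now apply the lemma to $h_j$. The resulting $\nu$ is supported in $\{\xi(V)=0\}$. By \eqref{eq:flow}, for each $t\in[0,1]$,
\[
1=\lim\|P_th_j\|^2=\int w_t^2a_{\phi_t}\,d\nu,\qquad
|\zeta|^{2m}=\lim\|\Lp^mP_th_j\|^2=\int w_t^2a_{T^m\circ\phi_t}\,d\nu .
\]
Integrating both identities in $t$ and using \eqref{eq:theta} gives $|\zeta|^{2m}\le\theta_m$. \qed

\section{Proof of Lemma \ref{lem:trace}}\label{sec:trace}

Let $\chi$ be a real even Schwartz function whose Fourier transform is compactly supported and equal to $1$ near $0$. Let $Q_\ve$ be the convolution with $\chi_\ve:=\ve^{-d}\chi(\cdot/\ve)$. Its rank is at most $C\ve^{-d}$.

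The operators $Q_\ve$ are uniformly bounded on $\Hs^s$. By duality and interpolation, it is enough to bound the commutator $[V,Q_\ve]$ on $L^2$ and on $H^1$. After an integration by parts its kernel is
\[
\nabla\chi_\ve(x-y)\cdot(V(x)-V(y))+\chi_\ve(x-y)\dv V(y),
\]
so Schur's test gives the bound on $L^2$. The bound on $H^1$ follows from
\[
\partial_i[V,Q_\ve]=[V,Q_\ve]\partial_i+[(\partial_iV)\cdot\nabla,Q_\ve].
\]
Trigonometric polynomials are dense in $\Hs^s$, so $Q_\ve\to\Id$ strongly.

The following is essentially \cite[Sub-lemma 3.2]{Li}. The appendix contains a short proof.

\begin{sublem}\label{sub:density}
There is $\delta_0>0$ such that, for every $n$, the image of Lebesgue measure under $x\mapsto x-T^nx$ has a density $\gamma_n$ on $\{|w|<\delta_0\}$, with $\gamma_n(0)=\Gamma_n$ and $\sup_n\|\gamma_n\|_{\Co^r}<\infty$.
\end{sublem}

Computing the trace of the finite rank operator $Q_\ve\Lp^n$ on Fourier modes gives
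\[
\tr(Q_\ve\Lp^n)=\int_{\To^d}\sum_{k\in\Z^d}\chi_\ve(x-T^nx+k)\,dx=\Gamma_n+\Or(\ve^r),
\]
uniformly in $n$. Indeed, outside $\{|w|<\delta_0\}$ the function $\chi_\ve$ contributes less than any power of $\ve$. Inside, one uses Taylor's formula for $\gamma_n$ and the vanishing of all moments of $\chi$ of positive order.

Let $\Pi$ be the spectral projection of $\Lp$ for $\{|\zeta|>\sigma\}$, and let $E$ be its range, of finite dimension $N$. Put $L:=\Lp|_E$ and $B_\ve:=\Pi Q_\ve|_E$, so that $B_\ve\to\Id$. The operator $Q_\ve\Lp^m(\Id-\Pi)$ has rank at most $C\ve^{-d}$ and norm at most $C\sigma^m$. Hence
\[
\Gamma_m=\tr(B_\ve L^m)+\Or(\ve^r+\ve^{-d}\sigma^m).
\]
Choose $\ve_n:=\sigma^{n/(r+d)}$ and set $b_n(m):=\tr(B_{\ve_n}L^m)$. Then
\begin{equation}\label{eq:bn}
|\Gamma_m-b_n(m)|\le C\bar\sigma^n\qquad\text{for all }m\ge n .
\end{equation}

No rate of convergence is known for $B_\ve$, but \eqref{eq:bn} supplies the one that is needed. The sequences $(\tr(BL^m))_{m\ge0}$, with $B\in\operatorname{End}(E)$, form a finite dimensional space. By the Cayley--Hamilton theorem, the maximum modulus of the first $N$ terms is a norm on it. The shift $\tau$ acts on this space, and its eigenvalues are those of $L$. Write $b=b^++b^-$ for the splitting corresponding to the eigenvalues of modulus larger and smaller than $\bar\sigma$.

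We have $b_n\to b_\infty:=(\tr L^m)_m$, and $b_\infty^+(m)=\sum_{|\zeta|>\bar\sigma}\zeta^m$. By \eqref{eq:bn}, $\|\tau^{j+1}(b_{j+1}-b_j)\|\le C\bar\sigma^j$. On the $+$ subspace, $\|\tau^{-k}\|\le C\sigma_1^{-k}$ for some $\sigma_1>\bar\sigma$. Therefore
\[
\|\tau^n(b_\infty^+-b_n^+)\|\le C\sum_{j\ge n}\sigma_1^{n-j-1}\bar\sigma^j\le C\bar\sigma^n .
\]
Also $\|\tau^nb_n^-\|\le C\bar\sigma^n$, because the $b_n$ are bounded. Thus $b_n(n)=b^+_\infty(n)+\Or(\bar\sigma^n)$, and \eqref{eq:bn} with $m=n$ proves the lemma. \qed

\section{Proof of Theorem \ref{thm:open}}\label{sec:open}

In this section $s=1/8$, and the constants $C$ depend only on $d$.

\subsection*{The maps}
For a large integer $N$, let $A^{-1}\in GL_d(\Z)$ be the companion matrix of
\[
x(x-1)\prod_{i=1}^{d-2}(x-iN)-(-1)^d .
\]
As $N\to\infty$, this polynomial changes sign on shrinking intervals around $0$, around each $iN$, and just to the right of $1$. So $A$ has simple real eigenvalues $\Lambda,\lambda_c,\lambda_1,\dots,\lambda_{d-2}$, with
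\[
\tfrac12<\lambda_c<1,\qquad\lambda_c\to1,\qquad0<\lambda_i\le2/N,\qquad|\Lambda|\lambda_c\textstyle\prod_i\lambda_i=1 .
\]
In particular $|\Lambda|\lambda_i>1$ for every $i$. Hence $|\Lambda|\ge N/2$ and $A$ is bunched.

Choose $k\in\Z^d$ orthogonal to no eigenvector of $A$. Normalise the eigenvectors $e_u,e_c,e_1,\dots,e_{d-2}$ so that $2\pi k\cdot e=1$ for each of them. For small $\ve>0$, define
\[
T_\ve(x):=Ax+\ve\sin(2\pi k\cdot x)\,e_c,\qquad c(x):=\cos(2\pi k\cdot x).
\]
Use the Euclidean norm for which $e_u,\ \hat e_c:=\ve e_c,\ e_1,\dots,e_{d-2}$ is an orthonormal frame. In this frame the nonlinearity stays visible as $\ve\to0$:
\begin{equation}\label{eq:DT}
DT_\ve e_u=\Lambda e_u+c\,\hat e_c,\quad DT_\ve\hat e_c=(\lambda_c+\ve c)\hat e_c,\quad DT_\ve e_i=\lambda_ie_i+c\,\hat e_c .
\end{equation}
Let $\ell$ be the $e_u$ coordinate. Then $V=e_u+\alpha_\ve\hat e_c$, where
\[
\Lambda\,\alpha_\ve\circ T_\ve=(\lambda_c+\ve c)\alpha_\ve+c .
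\]
Thus $\kappa=1/\Lambda$, $\omega=0$ and $w_t=1$. The series solving the last equation converges in $\Co^1$, uniformly in $\ve$ (see \eqref{eq:series}). So
\[
\alpha_\ve\to\alpha_0:=\sum_{j\ge1}\Lambda^{-j}\lambda_c^{j-1}\,c\circ A^{-j}\qquad\text{in }\Co^1 .
\]
By \eqref{eq:DT}, $\|DT_\ve\|\le C|\Lambda|$, and therefore $\vartheta_1\le C|\Lambda|^{-2+2s}\le CN^{-1/4}$. I will show that
\begin{equation}\label{eq:goal}
\limsup_{\ve\to0}\theta_1\le CN^{-1/4}.
\end{equation}

\subsection*{The limit problem}
Write $\xi_u,\xi_c,\xi_i$ for the values of a covector on the frame, and $\partial_i$ for the derivative along $e_i$. The covector $\xi(t):=\xi\circ(D_x\phi_t)^{-1}$ solves $\dot\xi=-\xi\circ DV$.

As $\ve\to0$, the flow $\phi_t(x)$ tends to $x+te_u$, and the matrices of $DV$ and $DT_\ve$ in our frame converge uniformly. The Jacobians of $\phi_t$ and $T_\ve$ tend to $1$ in modulus. So it suffices to bound the quotient in \eqref{eq:theta} for the limit system. There, by the equation for $\xi(t)$ and the constraint $\xi(V)=0$,
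\[
\dot\xi_c=0,\qquad\dot\xi_i=-\xi_c\,(\partial_i\alpha_0)(x+te_u),\qquad\xi_u=-\xi_c\,\alpha_0(x+te_u).
\]
By \eqref{eq:DT}, the $i$-th component of $\xi(t)\circ(DT)^{-1}$ is $g_i(t)/\lambda_i$, where
\[
g_i(t):=\xi_i(t)-\lambda_c^{-1}\xi_c\cos(2\pi k\cdot x+t).
\]
The quotient to be bounded is therefore at most
\begin{equation}\label{eq:quot}
CN^{-1/4}\,\frac{\int_0^1\big(\max_i|g_i(t)|\big)^{-1/4}dt}{\int_0^1|\xi(t)|^{-1/4}dt}.
\end{equation}
If $\xi_c=0$, then $\xi_u=0$ and $g_i=\xi_i$ is constant, so the fraction is bounded by $C$. Otherwise we may assume $\xi_c=1$, by homogeneity. Then
\[
\dot\xi_i(t)=\sum_{j\ge1}\lambda_c^{j-1}(\Lambda\lambda_i)^{-j}\sin\big(2\pi k\cdot A^{-j}x+\Lambda^{-j}t\big).
\]
Since $|\Lambda\lambda_i|>1$, all derivatives of $\xi_i$ of order at least two are bounded by $\sum_j|\Lambda|^{-j}\le4/N$.

Let $K:=1+\max_i(|\xi_i(0)|+|\dot\xi_i(0)|)$, and fix an index $i$ attaining the maximum. Then $|\xi(t)|\le CK$ on $[0,1]$. The function $g:=g_i/K$ is within $C/N$, in $\Co^4[0,1]$, of
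\[
K^{-1}\big(\xi_i(0)+\dot\xi_i(0)t-\lambda_c^{-1}\cos(2\pi k\cdot x+t)\big).
\]
The latter ranges in a fixed compact set of non-zero solutions of $f''''+f''=0$. A non-zero solution never vanishes together with its first three derivatives. So, for $N$ large,
\[
\|g\|_{\Co^4}\le C,\qquad\max_{0\le n\le3}|g^{(n)}(t)|\ge C^{-1}\quad\text{for all }t\in[0,1].
\]
Hence $[0,1]$ splits into at most $C$ intervals, on each of which a single derivative $g^{(n)}$, $0\le n\le3$, has modulus at least $C^{-1}$. The elementary sublevel set estimate on each interval shows that $\{|g|\le\delta\}$ has measure at most $C\delta^{1/3}$. It follows that $\int_0^1|g|^{-1/4}\le C$. The fraction in \eqref{eq:quot} is thus at most $CK^{-1/4}/K^{-1/4}=C$, which proves \eqref{eq:goal}.

\subsection*{Conclusion}
Fix $N$ large and then $\ve$ small. With the norm and the form $\ell$ now fixed, $\theta_1$ and $\vartheta_1$ are continuous in $T$, by Lemma \ref{lem:reg}. So $\rho_{1/8}(T)\le CN^{-1/8}$ on a neighbourhood of $T_\ve$.

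On the other hand, take for $\mu$ in \eqref{eq:BT} the SRB measure, for which $h_\mu=\int\log|\det DT|_{E^u}|\,d\mu$. This gives $R_r(T)\le\exp(r\chi^s_\mu)$. The dominated splitting of $A$ persists, so $\chi^s_\mu\le|\log\lambda_c|+1/N$ if $\ve$ and the neighbourhood are small enough. Since $\lambda_c\to1$, both inequalities of the theorem hold for $N$ large. \qed

\section{Proof of Lemma \ref{lem:pert}}\label{sec:pert}

Here $d=2$, so $T$ is mixing, expansive, structurally stable and has the specification property (see \cite{KH}). Let $u:=\log\|DT|_{E^u}\|$ and $v:=-\log\|DT|_{E^s}\|$, and put
\[
u_n:=\sum_{j=0}^{n-1}u\circ T^j,\qquad v_{-n}:=\sum_{j=1}^nv\circ T^{-j}.
\]
Let $P$ be the topological pressure. The supremum in \eqref{eq:BT} is $\max\{P(-u-pv),P(-u-qu)\}$. Both pressures are continuous and strictly decreasing in their parameter, and vanish when it is $0$. So there are $p,q>0$ such that
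\begin{equation}\label{eq:gamma}
p+q=r,\qquad P(-u-pv)=P(-u-qu)=-\gamma,\qquad R_r(T)=e^\gamma .
\end{equation}
In what follows, the period $\per(x)$ is always the minimal one.

\begin{sublem}\label{sub:isolated}
Let $R'>e^\gamma$. There are arbitrarily large $m$, numbers $\ve\in(0,\frac14)$ and sets $\X$ of points of period $m$ such that:
\begin{enumerate}
\item each $x\in\X$ is at distance more than $2\ve$ from every other periodic point of period at most $m$;
\item $\ve^r\sum_{x\in\X}e^{-u_m(x)}\ge(R')^{-m}$.
\end{enumerate}
\end{sublem}

\begin{proof}
Consider the Bowen sets
\[
B_\delta(y;k,l):=\{y':\dist(T^jy,T^jy')\le\delta\ \text{ for }-k\le j\le l\}.
\]
For small $\delta$, local product structure and bounded distortion give the following standard facts. The Birkhoff sums of $u$ and $v$ over times in $[-k,l]$ vary by at most $C$ on $B_\delta(y;k,l)$. Moreover this set lies between the two discs centred at $y$ of radii
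\begin{equation}\label{eq:bowen}
C^{-1}\delta\min\{e^{-v_{-k}(y)},e^{-u_l(y)}\}\qquad\text{and}\qquad C\delta\max\{e^{-v_{-k}(y)},e^{-u_l(y)}\}.
\end{equation}
This is where the hypothesis $d=2$ is used.

Let $\mu_1,\mu_2$ be the equilibrium states of $-u-pv$ and $-u-qu$. Let $h_i$ be their entropies, and $\bar u_i,\bar v_i$ the integrals of $u,v$. Fix a small $\eta>0$. For large $L$ put $n_1:=\lfloor L/\bar v_1\rfloor$ and $n_2:=\lfloor L/\bar u_2\rfloor$. Below, $\Or(\eta L)$ denotes a quantity bounded by $C\eta L$, with $C$ independent of $\eta$, once $L$ is large in terms of $\eta$.

By Katok's entropy formula \cite[Theorem 1.1]{Ka} and the ergodic theorem, there is a small $\delta>0$ with the following property. For $L$ large there are $(n_i,\delta)$-separated sets $E_i$, with at least $e^{n_i(h_i-\eta)}$ points, on which the averages of $u,v$ over $n_i$ steps are within $\eta$ of $\bar u_i,\bar v_i$.

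Let $c$ be a specification gap for the precision $\delta/8$, and put $l:=n_2+c$ and $n:=n_1+l$. For each $(a,b)\in E_1\times E_2$ choose a point $y$ whose orbit $\delta/8$-follows that of $a$ during the times $[-n_1,0)$, and that of $b$ during $[c,l)$. The sets $B(y):=B_{\delta/8}(y;n_1,l)$ are pairwise disjoint, and on each of them
\begin{equation}\label{eq:sums}
\begin{split}
&v_{-n_1}=L+\Or(\eta L),\qquad u_l=L+\Or(\eta L),\\
&u_n\circ T^{-n_1}=n_1\bar u_1+n_2\bar u_2+\Or(\eta L).
\end{split}
\end{equation}
The next step is to find an isolated periodic point in each $B(y)$.

By \eqref{eq:bowen}, $B(y)$ contains a disc of radius $\ve_0=e^{-L+\Or(\eta L)}$. By expansivity, $B(y)$ contains at most one point of $\Fix T^j$ for each $j\le n$. Hence it contains an open disc $U$, of radius $\ve_1:=\ve_0/(n+1)$, in which there is no point of period at most $n$.

Let $y'$ be the centre of $U$. By \eqref{eq:bowen} and \eqref{eq:sums}, for a suitable $k=\Or(\eta L)$ the set $B_{\delta/8}(y';n_1+k,l+k)$ lies within $\ve_1/2$ of $y'$. By specification it contains a periodic point $x_0$ of period at most $n^*:=n+2k+c+1$. Among all periodic points, choose $x$ minimising
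\[
\per(x)+\frac{2n^*}{\ve_1}\dist(x,x_0).
\]
The minimum is at most $n^*$, so $\dist(x,x_0)<\ve_1/2$. Thus $x\in U$, and $m:=\per(x)$ lies in $(n,n^*]$. By minimality, every point of smaller period is at distance at least $\ve_1/(2n^*)$ from $x$. By expansivity, no other point of $\Fix T^m$ lies in $B_{\delta/8}(x;n_1,l+m-n)$, and this set contains a disc centred at $x$ of radius $e^{-L+\Or(\eta L)}$. So $x$ satisfies (1) with some $\ve=e^{-L+\Or(\eta L)}$, which can be taken the same for all pairs $(a,b)$.

At least a fraction $1/n^*$ of the points $x$ obtained in this way share the same period $m=n_1+n_2+\Or(\eta L)$. Let $\X$ be the set of these points. By \eqref{eq:sums} and \eqref{eq:gamma},
\begin{align*}
\log\Big(\ve^r\sum_{x\in\X}e^{-u_m(x)}\Big)
&\ge-rL+n_1(h_1-\bar u_1)+n_2(h_2-\bar u_2)+\Or(\eta L)\\
&=-rL+n_1(p\bar v_1-\gamma)+n_2(q\bar u_2-\gamma)+\Or(\eta L)\\
&=-\gamma m+\Or(\eta L).
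\end{align*}
Since $m$ is comparable with $L$, property (2) holds if $\eta$ is small enough.
\end{proof}

Apply the sub-lemma with $e^\gamma<R'<R$. For $x\in\X$, let $(y_1,y_2)$ be linear coordinates of determinant one whose axes are $E^u(x)$ and $E^s(x)$. They can be chosen uniformly bounded. Let $\psi$ be a smooth function supported in the open unit disc and equal to $1$ near $0$. Let $\Phi^t_x$ be the Hamiltonian flow of $\psi(y)y_1y_2$. Put $\tau:=\ve^r/m$ and
\[
S_m(x+\ve y):=x+\ve\,\Phi_x^\tau(y)\qquad(x\in\X,\ |y|\le1),
\]
with $S_m=\operatorname{id}$ elsewhere. By (1) these discs are disjoint. So $S_m$ is a smooth area preserving diffeomorphism, and
\[
\|S_m-\operatorname{id}\|_{\Co^{r+1}}\le C\tau\ve^{-r}=C/m .
\]
By (1) again, $S_m$ fixes every point of period at most $m$. Its derivative at such a point is the identity, except on $\X$, where it is $\operatorname{diag}(e^\tau,e^{-\tau})$ in the splitting $E^u\oplus E^s$.

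For large $m$ the map $T_m=S_m\circ T$ is conjugate to $T$, so it has the same number of fixed points of each iterate. Therefore $\Fix T_m^j=\Fix T^j$ for $j\le m$. Orbits of period less than $m$ avoid $\X$, so $\Gamma_j(T_m)=\Gamma_j(T)$ for $j<m$.

Let $x\in\Fix T^m$, let $\Lambda_u,\Lambda_s$ be the eigenvalues of $D_xT^m$, and let $k\ge0$ be the number of points of $\X$ on the orbit of $x$. The eigenvalues of $D_xT_m^m$ are $\Lambda_ue^{k\tau}$ and $\Lambda_se^{-k\tau}$. For large $m$ and all $t\ge0$,
\[
\frac d{dt}\log\big|(1-\Lambda_ue^t)(1-\Lambda_se^{-t})\big|\ge\frac12 .
\]
So no term of $\Gamma_m$ increases, and each term with $x\in\X$ is multiplied by at most $e^{-\tau/2}$. By (2),
\[
\Gamma_m(T)-\Gamma_m(T_m)\ge C^{-1}\tau\sum_{x\in\X}e^{-u_m(x)}\ge\frac{(R')^{-m}}{Cm}\ge R^{-m}
\]
for large $m$. \qed

\appendix
\section{Proofs of Lemma \ref{lem:reg} and Sub-lemma \ref{sub:density}}

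\begin{proof}[Proof of Lemma \ref{lem:reg}]
By bunching there is $\beta<1$ such that, uniformly for nearby maps,
\[
\|D_xT^{-j}|_{E^u}\|\le C\beta^j,\qquad\|D_xT^{-j}\|\,\|D_xT^{-j}|_{E^u}\|\le C\beta^j .
\]
The $\Co^1$ section theorem \cite[Theorem 3.5]{HPS} then shows that $V$ is $\Co^1$, and hence so is $\kappa$.

Let $\pi:=\Id-V\otimes\ell$. The maps $(\pi\circ T^j)DT^j$, $j\geq0$, are uniformly bounded, because $\pi$ vanishes on $E^u$. Differentiating $V\circ T=\kappa\,DT\,V$ shows that $W:=\pi\,DV$ satisfies
\[
W\circ T=\kappa\,(\pi\circ T)\big[DT\,W+D^2T(V,\cdot)\big](DT)^{-1}.
\]
The $j$-th iterate of the linear part of this equation has norm at most $C\beta^j$. So $W$ is the sum of a uniformly convergent series whose terms depend continuously on $T$. Since $\ell(DV)=-(D\ell)(V)$, the field $V$ depends continuously on $T$ in $\Co^1$.

Next, let $M$ and $f$ be $\Co^1$, and suppose that $M^{(j)}:=(M\circ T^{j-1})\cdots M$ satisfies $\|M^{(j)}\|\le C|\kappa^{(j)}|$. The unique continuous solution of $g\circ T=Mg+f$ is
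\begin{equation}\label{eq:series}
g=\sum_{j\ge0}(M^{(j)}\circ T^{-j})\,(f\circ T^{-j-1}).
\end{equation}
The derivative of the $j$-th term at $x$ is bounded by
\[
C\sum_{l\le j+1}\|D_xT^{-j}|_{E^u}\|\,\|D_xT^{-l}\|\le C(j+1)\beta^j ,
\]
so $g\in\Co^1$. This applies to $Z:=WV$, which solves
\[
Z\circ T=\kappa^2(\pi\circ T)\big[DT\,Z+D^2T(V,V)\big],
\]
where $D^2T\in\Co^1$ because $r\ge2$. Hence $DV\,V\in\Co^1$. As $1/\kappa=(\ell\circ T)(DT\,V)$, it follows that $V\kappa\in\Co^1$. Now \eqref{eq:series} with $M=\kappa$ and $f=V\kappa$ gives $\omega\in\Co^1$, and also its continuous dependence on $T$ in $\Co^0$.
\end{proof}

\begin{proof}[Proof of Sub-lemma \ref{sub:density}]
All constants are independent of $n$ and of $x\in\Fix T^n$. Put $x_j:=T^jx$, and for $y\in(\R^d)^{\Z/n\Z}$ define, using a lift of $T$,
\[
G(y)_j:=y_{j+1}-\big(T(x_j+y_j)-T(x_j)\big).
\]
By hyperbolicity, $DG(0)^{-1}$ is uniformly bounded on $\ell^1$, $\ell^2$ and $\ell^\infty$. The map $G$ is uniformly $\Co^{r+1}$ near $0$, both on $\ell^1$ and on $\ell^\infty$. By the inverse function theorem, for $|w|<\delta_0$ the equation $G(y)=(0,\dots,0,w)$ has a unique solution $y(w)$ in a fixed small ball of $\ell^\infty$. Moreover $w\mapsto y(w)\in\ell^1$ is uniformly $\Co^{r+1}$.

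The point $x':=x+y(w)_0$ solves $x'-T^nx'=w$. Conversely, if $\delta_0$ is small, the closing lemma and expansivity show that every solution of this equation arises from exactly one $x\in\Fix T^n$. Block elimination gives $|\det DG(y(w))|=|\det(\Id-D_{x'}T^n)|$. Hence
\[
\gamma_n(w)=\sum_{x\in\Fix T^n}\frac{|\det(\Id+K_x(w))|^{-1}}{|\det(\Id-D_xT^n)|},
\]
where $K_x(w):=DG(0)^{-1}\big(DG(y(w))-DG(0)\big)$.

The matrix $DG(y)-DG(0)$ is block diagonal, with blocks $D_{x_j}T-D_{x_j+y_j}T$. So it is uniformly $\Co^r$ as a map from $\ell^1$ to the trace class operators on $\ell^2$. Thus $K_x$ is uniformly $\Co^r$ in trace norm and, after shrinking $\delta_0$, its trace norm is at most $1/2$. On that ball the function
\[
\det(\Id+K)^{-1}=\exp\sum_{k\ge1}\frac{(-1)^k}k\tr K^k
\]
is bounded below and has bounded derivatives of each order, independently of the dimension. Consequently $\|\gamma_n\|_{\Co^r}\le C\Gamma_n$ and $\gamma_n\ge\Gamma_n/C$. Since $\int\gamma_n\le1$, the second inequality gives $\Gamma_n\le C$, and the sub-lemma follows.
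\end{proof}

\end{document}
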